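\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cW}{\mathcal{W}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\X}{\mathscr{X}}\newcommand{\E}{\mathscr{E}}
\newcommand{\m}{\mathfrak{m}}\newcommand{\ft}{\mathfrak{t}}\newcommand{\rb}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Res}{\mathrm{Res}}\newcommand{\Frob}{\mathrm{Frob}}
\begin{document}

\title{The dimension of eigenvarieties after solvable base change}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
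We prove a potential form of Urban's conjecture on the dimension of eigenvarieties, for $\PGL_n$ over CM fields and with no restriction on the defect. Take a numerically non-critical cuspidal point, ordinary or not, whose residual representation has large image and which satisfies some mild further conditions. We construct a solvable CM extension, split at $p$, over which every component through the base change of this point has exactly the predicted dimension. The proof uses no transcendence theory. The linear terms of the equations of the eigenvariety form a $p$-adic regulator which we cannot control, so we force their quadratic terms to be a regular sequence.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and results}

Hida families of modular forms and the Coleman--Mazur eigencurve fill up their weight spaces. Hida discovered that this fails for groups without discrete series, and that the size of the failure is governed by a non-abelian form of Leopoldt's conjecture \cite{Hid}. Urban \cite{Urb} extended Hida's prediction to all finite slopes.

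Let $G$ be a reductive group over $\Q$ which is split at $p$, and let $l(G)$ be its defect. Let $\X\to\cW$ be the eigenvariety which Hansen \cite{Han1,Han2} builds from the overconvergent cohomology $H^*(K^p,\mathcal{D}_\lambda)$ of Ash and Stevens. The following is Conjecture 1.5 of \cite{Han1}.

\textbf{Conjecture 1.1 (Hida, Urban).} \emph{If $x\in\X$ is a non-critical cuspidal classical point of regular weight, then $\X$ has pure dimension $\dim\cW-l(G)$ at $x$.}

Newton proved the lower bound in his appendix to \cite{Han1}. Hansen proved that the codimension is positive when $l(G)>0$, which settles the case $l(G)\le1$. This is still the known range recorded in \cite{BGW}, where the conjecture serves as a hypothesis, as it does in \cite{HT}. In this article we prove the upper bound in arbitrary defect, at the price of a solvable base change.

Let $F$ be an imaginary CM field with maximal real subfield $F^+$. Let $n\ge2$, and let $p>4n^2$ be a prime which splits completely in $F$. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\mathbf{A}_F)$, unramified above $p$, and let $\rho$ be its $p$-adic Galois representation \cite{HLTT,Sch}. For $w|p$, the representation $\rho|_{G_{F_w}}$ is crystalline with Hodge--Tate weights $h_{w,1}<\dots<h_{w,n}$, and its Frobenius eigenvalues are the normalized Satake parameters of $\pi_w$ \cite{AHTW}. An ordering $\varphi_{w,1},\dots,\varphi_{w,n}$ of these for each $w$ is a \emph{refinement}. We make four assumptions.

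\begin{itemize}
\item[(a)] For each $w|p$ the $\varphi_{w,i}$ are distinct, and the refinement is numerically non-critical:
\[v_p(\varphi_{w,1}\cdots\varphi_{w,i})<h_{w,1}+\dots+h_{w,i-1}+h_{w,i+1}\qquad(1\le i<n).\]
\item[(b)] $\SL_n(k_0)\subseteq\rb(G_F)\subseteq\overline{\mathbf{F}}_p^\times\GL_n(k_0)$ for some finite field $k_0$.
\item[(c)] If $\ad^0\rb$ extends to $G_{F^+}$, then both eigenspaces of every complex conjugation on the extension have dimension at most $\frac12n(n+1)-1$.
\item[(d)] $H^0(F_w,\ad\,\rho(1))=0$ for every finite place $w\nmid p$.
\end{itemize}

Condition (c) is an oddness condition. It is empty unless $\ad^0\rb$ is isomorphic to its complex conjugate. Condition (d) is predicted by local-global compatibility, and it holds wherever $\pi$ is unramified or $\rho$ is pure. We assume neither ordinarity nor self-duality.

The refined representation $\pi$ gives a point $x$ of the eigenvariety at any tame level where $\pi$ has fixed vectors. If $F'/F$ is a tower of cyclic extensions split at $p$, its base change \cite{ArC} likewise gives a point $x'$.

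\textbf{Theorem 1.2.} \emph{Assume \emph{(a)--(d)}. There are CM fields $F'$ of arbitrarily large degree, obtained from $F$ by successive cyclic extensions and totally split at $p$, for which the following hold at every tame level where $x'$ is defined.}

\emph{i. If $\pi$ has trivial central character and $G=\Res_{F'/\Q}\PGL_n$, then every irreducible component of $\X$ through $x'$ has dimension}
\[\dim\cW-l(G)=(n-1)[F'^+:\Q].\]

\emph{ii. If $G=\Res_{F'/\Q}\GL_n$, then every irreducible component of $\X$ through $x'$ has dimension between $\dim\cW-l(G)$ and $\dim\cW-l(G)+\delta_{F'}$, where $\delta_{F'}$ is the classical Leopoldt defect of $F'$ at $p$.}

The defect $l(G)$ is $(n-1)[F'^+:\Q]$ in i.\ and $n[F'^+:\Q]-1$ in ii. The term $\delta_{F'}$ comes only from twists by characters. When $\pi$ has no symmetry under complex conjugation we can say more about the geometry.

\textbf{Theorem 1.3.} \emph{In the situation of Theorem 1.2.i, suppose that $\ad^0\rho$ is not isomorphic to its complex conjugate. Then $F'$ can be chosen so that $\X^{\mathrm{red}}$ is a normal local complete intersection at $x'$, whose completed local ring is the trianguline deformation ring of $\rho|_{G_{F'}}$ with fixed determinant. In particular, exactly one irreducible component passes through $x'$.}

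\textbf{Corollary 1.4.} \emph{Let $\pi$ correspond to a modular elliptic curve over $F$ without complex multiplication. Then the conclusion of Theorem 1.2.i holds for all but finitely many primes $p$ split completely in $F$. Here we take the unit root at the ordinary places above $p$, and either root at the supersingular ones.}

We do not prove Conjecture 1.1 over the original field $F$, and we do not see how to descend it from $F'$. Nor do we show that $\X$ is smooth at $x'$.

\subsection{The equations of an eigenvariety}

Near $x$, the eigenvariety lies in a space of trianguline Galois representations. This space has expected dimension $e=(n-1)[F^+:\Q]$, and its tangent space has dimension $e+s$, where $s$ is the dimension of a dual Selmer group. One expects $s=0$. This is the non-vanishing of a $p$-adic regulator, and base change can only increase $s$. However, the dimension conjecture asks only that $s$ equations in $e+s$ variables be independent. There are three steps.

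First, we find cyclic extensions of degree $p^N$ in which $s$ does not grow. They supply many new variables and no new equations.

Second, we compute the quadratic terms of the old equations in the new variables. These terms are indexed by the characters $\psi$ of the cyclic group. As functions of $\psi$ they have a simple pole at $\psi=1$, whose residue is a sum of Lie brackets at the tamely ramified primes. The contribution from the places above $p$ is unknown, but it has no pole. So Chebotarev's theorem lets us make every quadric have large rank, and quadrics of large rank form a regular sequence.

The second step works only at points with no symmetry under complex conjugation, whereas the main supply of classical points consists of conjugate self-dual ones. The third step deals with this. Any subvariety of excess dimension contains asymmetric points, which need not be classical. We apply the second step at such a point and conclude by Noetherian induction.

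\subsection{The relation to earlier work}

The link between Conjecture 1.1 and adjoint Selmer groups is developed by Calegari--Mazur \cite{CM} and Hansen--Thorne \cite{HT}. Hida \cite{Hid} and Khare--Thorne \cite{KT} explain how the conjecture at induced representations leads to Leopoldt's conjecture. Our method gives nothing in the abelian setting, where the bracket is zero.

The only recent automorphic results we need, beyond those already cited, are McDonald's theorem that points of these eigenvarieties are trianguline \cite{McD} and A'Campo's rigidity theorem \cite{AC}.

Several of our tools are borrowed. Controlling Selmer groups in cyclic extensions by transverse local conditions is the method of Mazur and Rubin \cite{MR}. Primes with trivial Frobenius modulo $p^N$, together with error bounds from Lazard's theory, are used by Fakhruddin, Khare and Patrikis \cite{FKP}. That quadratic terms of deformation rings are cup products goes back at least to Goldman and Millson \cite{GM}. Labute \cite{Lab} and Schmidt \cite{Schm} use tame primes to make the quadratic relations of a pro-$p$ Galois group generic. The algebra in Appendix A is the simplest case of an argument of Birch \cite{Bir}.

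\subsection*{Notation and terminology}

We write $K=F^+$, $d=[K:\Q]$, $e(F)=(n-1)d$ and $b_n=\frac12n(n+1)-1$. The coefficient field $E/\Q_p$ is finite, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. We enlarge it when convenient. The cyclotomic character $\varepsilon$ has weight $-1$, and $\mathrm{z}$ is the identity character of $\Q_p^\times$. Cochains are continuous, and $h^i=\dim H^i$. The group $G_{K,\Sigma}$ allows ramification at $\Sigma$ and at infinity.

\section{Background material}

\subsection{Spaces of trianguline representations}

Call a triple $(F,S,\rb)$ \emph{prepared} if the following hold:
\begin{itemize}
\item $p$ splits completely in $F$, and $\rb$ satisfies (b) and (c);
\item $F/K$ is unramified at all finite places;
\item $S$ is a finite set of finite places of $K$, all split in $F$, which contains the places above $p$ and outside which $\rb$ is unramified.
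\end{itemize}
Fix such a triple, and a lift $\mu$ of $\det\rb$ unramified outside $S$. Set $M=\Ind_F^K\ad^0\rb$ and $M^*=M^\vee(1)$. Either $M$ is absolutely irreducible, or it is the sum of the two non-isomorphic extensions of $\ad^0\rb$. In both cases we write $M=\bigoplus M_i$ for its decomposition into irreducibles.

A tuple $\delta=(\delta_1,\dots,\delta_n)$ of characters of $\Q_p^\times$ is \emph{generic} if no ratio $\delta_i/\delta_j$ with $i\ne j$ has the form $\mathrm{z}^m$ or $\varepsilon\mathrm{z}^m$ with $m\in\Z$. Consider the pairs $(r,\delta)$ where $\delta$ is generic and $r$ is a trianguline lift, with parameter $\delta$, of a given residual representation of $G_{\Q_p}$. They form a smooth Zariski open subspace $U$ of the trianguline variety $X_{\mathrm{tri}}$, of dimension $n^2+\frac12n(n+1)$. The completion of $U$ at $(r,\delta)$ represents the lifts of $r$ to which the triangulation lifts. See \cite[Th\'eor\`eme 2.6]{BHS} and its proof, and \cite[\S2.3]{BC}.

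Let $\E(F)$ be the rigid space of tuples $y=(\rho_y,(\delta_{y,w})_{w|p})$ such that:
\begin{itemize}
\item $\rho_y$ is a deformation of $\rb$ with determinant $\mu$, unramified outside $S$;
\item for $w|p$, the pair $(\rho_y|_{G_{F_w}},\delta_{y,w})$ lies in $U$ and has distinct Sen weights;
\item $H^0(F_w,\ad^0\rho_y(1))=0$ at the remaining places $w$ above $S$.
\end{itemize}
It is locally closed in the product of the global deformation space with a space of characters. We write $R(F,y)$ for its completed local ring at $y$.

Given $y$, put $V=V_y=\Ind_F^K\ad^0\rho_y$, with its lattice $T=T_y=\Ind_F^K\mathfrak{sl}_n(\cO)$. This is a Lie algebra with $G_K$-action. The trace form $\langle\,,\rangle$ identifies it with its dual, and $T/\varpi=M$.

At each $w$ above $S$ consider the functor of lifts of $\rho_y|_{G_{F_w}}$ to Artin $E$-algebras which have determinant $\mu$ and, if $w|p$, carry a lift of the triangulation. This functor is formally smooth. For $v\in S$, the tangent spaces at the two places above $v$ give a space of cocycles $Z_v\subseteq Z^1(K_v,V)$, with image $L_v\subseteq H^1(K_v,V)$. The difference $\dim L_v-h^0(K_v,V)$ is $2b_n$ if $v|p$ and zero otherwise.

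The resulting Selmer group $\Sel(V)$ is the tangent space of $R(F,y)$. Let $\Sel^*\subseteq H^1(G_{K,S},V(1))$ be the dual Selmer group and let $s(F,y)$ be its dimension. The Greenberg--Wiles formula gives
\[\dim\Sel(V)-s(F,y)=2db_n-d(n^2-1)=e(F).\]

An extension $F'=FK'$ is \emph{admissible} if $K'/K$ is cyclic of $p$-power degree, split at $S$, and totally ramified at each of its ramified primes. Then $K'$ is totally real, and it is linearly disjoint from every extension of $K$ unramified outside $S$. So $F'$, with the places above $S$, is again prepared, and restriction defines a morphism $\E(F)\to\E(F')$. We use the same letter for a point and its image. A tower $F'/F$ of admissible extensions is \emph{neutral at $y$} if $s(F',y)=s(F,y)$.

\textbf{Lemma 2.1.1.} \emph{If $F'/F$ is neutral at $y$, then $R(F,y)$ is the quotient of $R(F',y)$ by an ideal with $e(F')-e(F)$ generators.}

\emph{Proof.} Since $s$ cannot decrease, each step of the tower is neutral, so we may assume that $F'/F$ is cyclic with group $\Delta$. This group acts on $R'=R(F',y)$. By Schur's lemma, a $\Delta$-invariant deformation extends uniquely to a deformation of $\rho_y$ with determinant $\mu$. At primes ramified in $F'/F$, inertia acts on the extension unipotently and through a finite group, hence trivially. The conditions at $S$ are unaffected, because $S$ splits. So $R(F,y)$ is the largest quotient of $R'$ on which $\Delta$ acts trivially.

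Choose a minimal set of generators of the maximal ideal of $R'$ consisting of $\Delta$-eigenvectors. The kernel is generated by the non-invariant ones. Their number is the difference of the tangent dimensions, which is $e(F')-e(F)$. $\square$

\subsection{Galois representations on eigenvarieties}

Let $\pi$ be as in the introduction. Choose an imaginary quadratic field $F_0$ which is split at $p$ and at every rational prime above which $F$ or $\pi$ ramifies. The field $FF_0$ is unramified over its real subfield at all finite places, and split over it above these primes. That real subfield is a quadratic extension of $K$, ramified above the discriminant of $F_0$. Hence replacing $F$ by $FF_0$ preserves (a)--(d), and it preserves the image of the Galois group on $\Ind\,\ad^0\rho$.

We therefore assume from now on that $F$ contains an imaginary quadratic field and that $(F,S,\rb)$ is prepared, with $\pi$ unramified outside $S$. We take $\mu=\det\rho$.

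By (a) and weak admissibility, the refinement defines a triangulation with parameter $\delta_{w,i}=\mathrm{z}^{-h_{w,i}}\mathrm{unr}(\varphi_{w,i})$. This parameter is generic, because the $\varphi_{w,i}$ are distinct and $\pi_w$ is generic. So we obtain a point of $\E(F)$, which we also call $x$.

\textbf{Lemma 2.2.1.} \emph{There is a rational prime $\ell\not\equiv1\pmod p$, split completely in $F$, such that $\rb$ is unramified with scalar Frobenius at every place above $\ell$. In particular $\rb$ is decomposed generic.}

\emph{Proof.} Let $\widetilde F$ be the Galois closure of $F/\Q$. Let $\Gamma$ be the joint projective image of $G_{\widetilde F}$ under all conjugates of $\rb$. Each projection of $\Gamma$ is trivial or lies between $\mathrm{PSL}_n(k_0)$ and $\PGL_n(k_0)$. A subdirect product of non-abelian simple groups is perfect, so $\Gamma^{\mathrm{ab}}$ is killed by $n$. On the other hand $\widetilde F(\mu_p)/\widetilde F$ is cyclic of degree $p-1>n$. So some element of $G_{\widetilde F}$ is trivial in $\Gamma$ but not on $\mu_p$. Now apply Chebotarev's theorem. $\square$

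Fu \cite{Fu} constructs eigenvarieties $\mathcal{E}^i$ for $\GL_n/F$ from the derived Jacquet module of completed cohomology. At a non-Eisenstein maximal ideal they are closed subspaces of the product of a Galois deformation space with the character space of the diagonal torus. Write $\delta$ for the second coordinate, twisted by $(1,\varepsilon^{-1},\dots,\varepsilon^{1-n})$.

\textbf{Theorem 2.2.2 (McDonald \cite[Theorem 1.1]{McD}).} \emph{Suppose that $F$ contains an imaginary quadratic field in which $p$ splits, and localize at a non-Eisenstein, decomposed generic maximal ideal. For every $y\in\mathcal{E}^i$ and $w|p$, the representation $\rho_y|_{G_{F_w}}$ is trianguline with parameter $\delta_{y,w}\cdot(\mathrm{z}^{m_1},\dots,\mathrm{z}^{m_n})$ for some $(m_j)\in\Z^n$. Its Sen weights are the weights of $\delta_{y,w}$.}

\textbf{Proposition 2.2.3.} \emph{For $\PGL_n$, the completed local ring of $\X^{\mathrm{red}}$ at $x$ is a quotient of $R(F,x)$. For $\GL_n$, it is a quotient of a power series ring in $d+1+\delta_F$ variables over $R(F,x)$.}

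\emph{Proof.} We first compare the different eigenvarieties near $x$, in the notation of \cite[\S2]{Han1}. For $\GL_n$, a point of $\X$ is a finite slope eigenpacket in $H^*(K^p,\mathcal{D}_\lambda)$, or equivalently in $H_*(K^p,\mathcal{A}_\lambda)$. By Poincar\'e duality it occurs in $H_c^*(K^p,\mathcal{A}_\lambda)$. The completed chain complex of the boundary is acyclic at non-Eisenstein ideals \cite[Theorem 4.2]{NT}, so the eigenpacket occurs in $H^*(K^p,\mathcal{A}_\lambda)$.

Now $\mathcal{A}_\lambda$ is the $\lambda$-eigenspace in the locally analytic functions on $N^\circ\backslash I$, on which the compact torus acts freely. The finite slope cohomology of this space of functions is the derived Jacquet module \cite[\S\S5--6]{Fu}. By the Hochschild--Serre spectral sequence, our point lies on some $\mathcal{E}^i$.

After shrinking the tame level, the locally symmetric space for $\GL_n$ is a principal bundle over the one for $\PGL_n$, under a compact abelian Lie group coming from the center. In the lowest degree where an eigenpacket for $\PGL_n$ occurs, it survives in the Leray spectral sequence. So it is an eigenpacket for $\GL_n$, and it has determinant $\mu$.

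These inclusions of sets of points are closed immersions of reduced spaces, since locally all the spaces embed in the product of $\cW$ with an affine space by finitely many Hecke operators. So Theorem 2.2.2 applies to $\X^{\mathrm{red}}$ near $x$.

Choose an affinoid neighborhood of $x$ on which the $|\delta_{w,i}(p)|$ are constant and $\delta_w$ is generic. Let $Y$ be an irreducible component of it through $x$, and fix $w$. Since $Y$ is not a countable union of proper Zariski closed subsets, a single tuple $(m_j)$ occurs in Theorem 2.2.2 on a Zariski dense subset of $Y$. Comparing Sen polynomials and specializing to $x$, we find that $h_{w,j}-m_j=h_{w,\sigma(j)}$ for some permutation $\sigma$. Submodules of \'etale $(\varphi,\Gamma)$-modules have nonnegative slope, and the slopes are constant on $Y$. Therefore
\[v_p(\varphi_{w,1}\cdots\varphi_{w,i})\ge h_{w,\sigma(1)}+\dots+h_{w,\sigma(i)}\quad\text{for all }i.\]
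By (a) we get $\sigma=1$, so all $m_j$ vanish. Hence $Y$ maps to $X_{\mathrm{tri}}$, and a neighborhood of $x$ maps to the open subspace $U$.

If the tame level involves places outside $S$, then by (d) every Artinian deformation of $\rho$ is unramified there. Finally, an Artinian deformation is uniquely the twist of one with determinant $\mu$ by a deformation of the trivial character. The latter form a smooth space of dimension $d+1+\delta_F$. $\square$

\textbf{Proposition 2.2.4.} \emph{The map from $\E(F)$ to the space of Sen weights is unramified at $x$.}

\emph{Proof.} The main theorem of \cite{AC} gives $H^1_f(F,\ad\,\rho)=0$ under the following conditions: $p>n$; $\rb$ is decomposed generic; $\rb(G_{F(\mu_p)})$ is enormous; $\rb$ is scalar on some element outside $G_{F(\mu_p)}$; and all local Weil--Deligne representations of $\rho$ are generic. These hold by (b), (d), Lemma 2.2.1 and the genericity of $\pi_w$ for $w|p$.

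A trianguline deformation of a non-critical generic refinement with constant weights is crystalline \cite[\S2.5]{BC}. Away from $p$ we have $H^1=H^1_f$ by (d). So a tangent vector with constant weights is zero. $\square$

\section{Selmer groups in cyclic extensions}

In this section $(F,S,\rb)$ is prepared, $x$ and $y$ are any two points of $\E(F)$ defined over $E$, possibly equal, and $N\ge1$. No automorphic forms appear.

\subsection{Auxiliary primes}

A prime $q\notin S$ of $K$ is \emph{auxiliary} if it splits completely in $F(\mu_{p^N})$ and has one of two types:
\begin{itemize}
\item[I.] $\rb(\Frob_w)$ has $n$ distinct eigenvalues for both places $w|q$;
\item[II.] $\Frob_q$ acts trivially on $(T_x\oplus T_y)/p^N$.
\end{itemize}
Let $T$ be $T_x$ or $T_y$. In type I we have $T=\ft\oplus\ft'$, where $\ft$ is an \emph{abelian} subalgebra fixed by Frobenius and $\Frob_q-1$ is invertible on $\ft'$. In type II we set $\ft=T$. In both cases $H^0(K_q,T/p^N)=\ft/p^N$ and $H^1(K_q,T/p^N)=\Hom(G_{K_q},\ft/p^N)$, and likewise modulo $\varpi$.

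A homomorphism $\chi:G_K\to\Z/p^N$ is \emph{admissible} if it is locally trivial at $S$, and its set $Q(\chi)$ of ramified primes is a nonempty set of auxiliary primes at each of which inertia surjects onto $\Z/p^N$. Such a $\chi$ cuts out an admissible extension.

For a finite set $Q$ of primes, let $\Omega_Q$ be the Kummer extension of $F(\mu_{p^N})$ which splits all classes in $H^1(G_{K,S\cup Q},\mu_{p^N})$. Suppose $q\notin S\cup Q$ splits completely in $\Omega_Q$. By Poitou--Tate duality there is then a character $\chi_q:G_K\to\Z/p^N$ which is totally ramified at $q$, unramified elsewhere, and locally trivial at $S\cup Q$.

Given an admissible $\chi$, we call an auxiliary prime $q\notin Q(\chi)$ \emph{new for $\chi$} if it splits completely in $\Omega_{Q(\chi)}$ and $\chi(\Frob_q)$ is the generator $1\in\Z/p^N$. Then $\chi+t\chi_q$ is admissible for every unit $t$, and it agrees with $\chi$ locally at $Q(\chi)$.

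\textbf{Lemma 3.1.1.} \emph{i. There is an admissible character ramified at a single prime, which has type I. Every admissible $\chi$ has infinitely many new primes of each type.}

\emph{ii. Let $\Omega/K$ be a finite solvable Galois extension containing $F(\mu_p)$, and let $H$ be the kernel of $G_\Omega$ acting on $M$. Then restriction to $H$ is injective on $H^1(K,M)$ and on $H^1(K,M^*)$.}

\emph{iii. The $\mathbf{F}_p[G_K]$-modules $M$ and $M^*$ have no common constituent.}

\emph{Proof.} i. Let $\Omega/K$ be solvable and Galois, containing $F$. The projective image of $G_\Omega$ under $(\rb,\rb^c)$ contains a subdirect product in $\mathrm{PSL}_n(k_0)^2$. This is either the full product or the graph of an automorphism, so it contains a pair of elements each having distinct eigenvalues. Taking $\Omega=\Omega_\emptyset$ gives the first claim.

For the second, put $Q=Q(\chi)$, and let $L_N$ be the extension of $F(\mu_{p^N})$ cut out by $(T_x\oplus T_y)/p^N$. The group $G_K$ acts on $\Gal(L_N\Omega_Q/L_N)$ through $\varepsilon$, which is nontrivial modulo $p$. So every abelian extension of $K$ inside $L_N\Omega_Q$ lies in $L_N$, and is unramified at $Q$. The field $K_\chi$ cut out by $\chi$ is therefore linearly disjoint from $L_N\Omega_Q$. This gives a Frobenius element of type II. Multiplying it by an element as in the previous paragraph, with $\Omega=\Omega_QK_\chi$, gives one of type I.

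ii. Let $L$ be the field cut out by $M\oplus k(1)$. A faithful representation in characteristic $p$, of dimension at most $p-2$, of a finite group with no nontrivial normal $p$-subgroup is semisimple \cite[Theorem A]{Gur}. Apply this to $\Gal(L/K)$ acting on the sum of $k(1)$ and an extension of $k$ by $M$ or $M^*$. The dimension is $2n^2$, so $H^1(\Gal(L/K),M)=H^1(\Gal(L/K),M^*)=0$. Also, an equivariant homomorphism from $\Gal(L\Omega/L)$ to $M$ or $M^*$ takes values in the $G_\Omega$-invariants, which vanish by (b). Now use inflation-restriction.

iii. The constituents of $M|_{G_F}$ and their Frobenius twists are self-dual. A common constituent would give one of them, say $M_0$, with $M_0(1)$ also self-dual, so that $M_0\simeq M_0(2)$. This contradicts the irreducibility of $M_0$ over $F(\mu_p)$, since $[F(\mu_p):F]=p-1>2$. $\square$

\subsection{Selmer complexes}

Fix an admissible $\chi$, and put $Q=Q(\chi)$ and $T=T_y$. Everything below applies equally to $x$.

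For $v\in S$ let $L_v^\circ\subseteq H^1(K_v,T)$ be the preimage of $L_v$. For $A=\cO/p^N$ or $k$, define a Selmer structure on $T\otimes A$ as follows. At $v\in S$ take the image of $L_v^\circ$. At $q\in Q$ take the \emph{transverse} condition $\chi\otimes(\ft\otimes A)$. Elsewhere take the unramified condition. Write $\Sel_\chi(T\otimes A)$ for the Selmer group. We say $\chi$ is \emph{unobstructed at $y$} if the dual Selmer group vanishes when $A=k$.

Let $\overline L_v=L_v^\circ/\varpi\subseteq H^1(K_v,M)$. Since $L_v^\circ$ is saturated and contains the torsion of $H^1(K_v,T)$,
\begin{equation}\label{dims}
\dim\overline L_v-h^0(K_v,M)=\dim L_v-h^0(K_v,V).
\end{equation}
The same identity holds separately at each of the two places of $F$ above $v$.

Put
\[\Lambda=\cO[X]/(1+X+\dots+X^{p^N-1}),\qquad\xi=X-1.\]
This ring is local, $\xi$ is a non-zero-divisor, and $\Lambda/\xi=\cO/p^N$. Expanding the defining relation in powers of $\xi$ shows that $p^N\in\xi^2\Lambda$, because $p$ is odd. Let $T^\pm=T\otimes\Lambda$, with the Galois action twisted by $X^{\pm\chi}$. Specializing $X$ to a nontrivial $p^N$th root of unity gives $V\otimes\psi^{\pm1}$ for a nontrivial character $\psi$ of $\Gal(K_\chi/K)$. These twists have no local cohomology at $Q$, and we define $\Sel(V\otimes\psi)$ by the conditions $L_v$ at $S$.

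\textbf{Proposition 3.2.1.} \emph{Suppose $\chi$ is unobstructed at $y$.}

\emph{i. The group $\Sel_\chi(T/p^N)$ is free of rank $e(F)$ over $\cO/p^N$, and its dual Selmer group vanishes. For either sign, each of its classes lifts to a class in $H^1(G_{K,S\cup Q},T^\pm)$ which lies in $L_v^\circ\otimes\Lambda$ for all $v\in S$.}

\emph{ii. The extension $FK_\chi/F$ is neutral at $y$.}

\emph{Proof.} Form the Selmer complex $C$ of $T^\pm$ in the sense of \cite{Nek}, with the following local conditions in degrees $0$ and $1$. At $v\in S$ take
\[[\,T\to Z_v\cap Z^1(K_v,T)\,]\otimes\Lambda.\]
At $q\in Q$ take
\[[\,\ft\otimes\Lambda\to d(\xi^{-1}\ft\otimes\Lambda)\,].\]
For $m\in\ft$, the cocycle $d(\xi^{-1}m)$ is integral and reduces to $\pm\chi\otimes m$ modulo $\xi$. In type II this uses $p^N\in\xi^2\Lambda$.

These are complexes of finite free $\Lambda$-modules, so $C$ is perfect and its formation commutes with derived base change. After base change to $A=\cO/p^N$ or $k$, each local complex has $H^0$ equal to $H^0(K_v,T\otimes A)$, and its $H^1$ maps isomorphically onto the local condition above. Hence $H^1(C\otimes^{\mathbf{L}}A)=\Sel_\chi(T\otimes A)$. By Poitou--Tate duality, $H^2(C\otimes^{\mathbf{L}}A)$ is dual to the dual Selmer group. The groups $H^0$ and $H^3$ vanish because $M$ and $M^*$ have no invariants.

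So $C\otimes^{\mathbf{L}}k$ is concentrated in degree one, where it has dimension $e(F)$ by (\ref{dims}). Therefore $C$ is quasi-isomorphic to a free module of rank $e(F)$ in degree one. This proves i. It also gives $\dim\Sel(V\otimes\psi)=e(F)$ for every $\psi\ne1$. By Shapiro's lemma the tangent space of $R(FK_\chi,y)$ is $\bigoplus_\psi\Sel(V\otimes\psi)$, and ii.\ follows. $\square$

\subsection{Existence of neutral extensions}

Let $q$ be new for $\chi$. Choose a Frobenius lift $\sigma$ and a tame inertia element $\tau$ with $\chi_q(\sigma)=0$ and $\chi_q(\tau)=1$. A class $a\in H^1(K_q,M)$ is given by its two values $a(\sigma),a(\tau)\in M^\sigma$. The transverse condition for $\chi_t=\chi+t\chi_q$ is
\begin{equation}\label{pencil}
a(\tau)=t\,a(\sigma).
\end{equation}
At $t=0$ this is the unramified condition, which is the one imposed by $\chi$.

\textbf{Lemma 3.3.1.} \emph{If $\chi$ is unobstructed at $x$ and $y$, and $q$ is new for $\chi$, then $\chi_t$ is unobstructed at $x$ and $y$ for some unit $t$.}

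\emph{Proof.} For either point, consider the map $a\mapsto a(\tau)-ta(\sigma)$ from the Selmer group relaxed at $q$ to $M^\sigma$. By duality, it is surjective exactly when the dual Selmer group for $\chi_t$ vanishes. It is surjective at $t=0$, and hence for all but at most $\dim M^\sigma\le2(n^2-1)$ values of $t\in\mathbf{F}_p$. Since $p-1>4(n^2-1)$, some nonzero $t$ works for both points. $\square$

\textbf{Proposition 3.3.2.} \emph{There is an admissible $\chi$, ramified only at primes of type I, which is unobstructed at both $x$ and $y$.}

\emph{Proof.} All auxiliary primes in this proof have type I.

\textbf{Step One: a point of a Grassmannian.} Put $\cL_i=\bigoplus_{v\in S}H^1(K_v,M_i)$ and $\cL=\bigoplus\cL_i$. Let $A(\chi)=\bigoplus A_i$ be the space of classes in $H^1(G_{K,S\cup Q(\chi)},M)$ which are transverse at $Q(\chi)$. Let $B(\chi)=\bigoplus B_i$ be the analogous space for $M^*$, with the dual conditions at $Q(\chi)$. Their images in $\cL$ and $\cL^\vee$ are exact annihilators of each other. Call $\chi$ \emph{faithful} if both localization maps are injective.

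Start with any admissible character. By Lemma 3.1.1.ii we can make it faithful by adding to $S$ finitely many primes which split in $FK_\chi$. We impose the unramified condition at these primes, so that no Selmer group changes and (\ref{dims}) still holds. Fix this larger $S$ for the rest of the proof.

For faithful $\chi$, the Greenberg--Wiles formula shows that $A_i$ has codimension
\[c_i=\sum_{v\in S\text{ or }v|\infty}h^0(K_v,M_i)\]
in $\cL_i$. Let $\omega(\chi)$ be the Pl\"ucker vector of $(A_i)$, defined up to a scalar, in
\[W=\bigotimes_i\textstyle\bigwedge^{\dim\cL_i-c_i}\cL_i.\]
Put $\overline L=\bigoplus_{v\in S}\overline L_v$. A faithful $\chi$ is unobstructed at $y$ if and only if $A(\chi)+\overline L=\cL$.

\textbf{Step Two: there is no numerical obstruction.} We claim that some subspaces of the $\cL_i$, of codimensions $c_i$, span $\cL$ together with $\overline L$. Let $P_i$ be the image of $\cL_i^\vee$ in $\overline L^\vee$. We need independent subspaces of the $P_i$ of dimensions $c_i$. There are at most two indices, so it suffices to check that $\sum c_i\le\dim\overline L$ and $c_i\le\dim P_i$.

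The first inequality holds because $\dim\overline L-\sum c_i=e(F)$. For the second, we may suppose there are two constituents. Choose one place $w$ above each $v\in S$. The summand $H^1(F_w,\ad^0\rb)$ of $H^1(K_v,M)$ projects isomorphically onto $H^1(K_v,M_i)$. Hence
\[\dim P_i\ge\sum_{v\in S}h^0(K_v,M_i)+db_n,\]
and this is at least $c_i$ by (c). This proves the claim.

Choose a complement to the sum of these subspaces inside $\overline L$. Wedging with it defines a nonzero linear form $f_y$ on $W$, and $f_y(\omega(\chi))\ne0$ implies that $\chi$ is unobstructed at $y$. Define $f_x$ in the same way.

\textbf{Step Three: the Pl\"ucker vectors span.} Let $f$ be a linear form on $W$ which is nonzero on some $\omega(\chi)$. Let $W_f$ be the span of all the $\omega(\chi)$ on which $f$ is nonzero. We claim that $W_f=W$. This finishes the proof: apply the claim first to any such $f$, to see that $f_x$ is nonzero on some $\omega(\chi)$, and then apply it to $f=f_x$.

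Fix a faithful $\chi$ with $f(\omega(\chi))\ne0$ and a new prime $q$, and put $r=\dim M^\sigma=2(n-1)$. Let $\widetilde A$ be the space obtained from $A=A(\chi)$ by relaxing the condition at $q$. Since $B(\chi)$ injects into $\cL^\vee$, evaluation at $\tau$ gives an exact sequence
\[0\to A\to\widetilde A\to M^\sigma\to0.\]
Contract a generator of $\det\widetilde A$ with the $r$ linear forms (\ref{pencil}), and localize at $S$. The result is a polynomial $\omega(t)$ of degree at most $r$ with values in $W$, and $\omega(0)=\omega(\chi)$. If $\omega(t)\ne0$, then $A(\chi_t)$ has the same dimension as $A$ and injects into $\cL$. In that case $\chi_t$ is faithful and $\omega(t)=\omega(\chi_t)$.

We have $f(\omega(t))\ne0$ for at least $p-r>r$ values $t\in\mathbf{F}_p$. By interpolation, $\omega'(0)\in W_f$. Modulo $\omega(\chi)$, this derivative is a tangent vector to the product of Grassmannians, that is, an element of
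\[\bigoplus_i\Hom(A_i,\cL_i/A_i)=\bigoplus_iA_i^\vee\otimes B_i^\vee.\]
To first order in $t$, a class $a\in A$ is corrected by $t$ times a class whose value at $\tau$ is $a(\sigma)$. By global reciprocity, the tangent vector is therefore a nonzero multiple of the bilinear form
\begin{equation}\label{tangent}
(a,b)\mapsto\langle a(\sigma),b(\sigma)\rangle,
\end{equation}
where both values are projected to the $\sigma$-invariants.

We now vary $q$. Take $H$ as in Lemma 3.1.1.ii, with $\Omega=\Omega_{Q(\chi)}K_\chi$. By Chebotarev's theorem we may replace $\sigma$ by $h\sigma$ for any $h\in H$, which adds $a(h)$ and $b(h)$ to the two values. The image of $H$ in $\bigoplus_iA_i^\vee\otimes M_i$ spans a $k[G_K]$-submodule. By Lemma 3.1.1.ii this is the whole module, since the $M_i$ are absolutely irreducible and distinct. The same holds for $B(\chi)$. By Lemma 3.1.1.iii, the joint image of $H$ is the product of the two images. Taking differences in each variable, we see that the forms (\ref{tangent}) span the whole tangent space.

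It follows that $W_f$ is stable under the Lie algebra $\bigoplus_i\mathfrak{gl}(\cL_i)$. But $W$ is irreducible under this algebra in any characteristic. Indeed, products of diagonal matrix units project onto each basis monomial, and the other matrix units connect all the monomials. So $W_f=W$. $\square$

\subsection{The quadratic relations}

Fix an admissible $\chi$. Put $Q=Q(\chi)$, $\Sigma=S\cup Q$, $F'=FK_\chi$, $\Delta=\Gal(F'/F)$ and $V=V_y$. In this subsection we enlarge $E$ to contain $\mu_{p^N}$.

For 1-cocycles $a$ and $b$ with values in $V\otimes\psi$ and $V\otimes\psi^{-1}$, define a $V$-valued 2-cocycle
\[\{a,b\}=\tfrac12\big([a\cup b]+[b\cup a]\big),\qquad[a\cup b](g,h)=[a(g),g\,b(h)].\]
Let $(A,\m)$ be an Artin local $E$-algebra with $\m^3=0$. Write a lift of $\rho_y$ to $A$ as $\exp(\mathbf{c})\rho_y$. The condition that it be a homomorphism is
\[d\mathbf{c}+\tfrac12[\mathbf{c}\cup\mathbf{c}]=0.\]
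After choosing a complement to $\m^2$ in $\m$, we split $\mathbf{c}=\mathbf{a}+\mathbf{w}$ into its linear and quadratic parts.

We define local 1-cochains $u_v(a,b)$, symmetric and bilinear, with $du_v(a,b)=-\{a,b\}$.
\begin{itemize}
\item Let $v\in S$, so that $\psi$ is locally trivial. The local lifting functor is formally smooth. The quadratic part of its universal lift defines $u_v:Z_v\times Z_v\to C^1(K_v,V)$. Every lift in the functor then satisfies
\begin{equation}\label{local}
\mathbf{w}-\tfrac12u_v(\mathbf{a},\mathbf{a})\in Z_v\otimes\m^2.
\end{equation}
We fix these maps once and for all, independently of $N$ and $\chi$.
\item Let $q\in Q$ and $\psi=1$. We make the same construction with the functor of unramified lifts.
\item Let $q\in Q$ and $\psi\ne1$. Locally $a=d\alpha$ and $b=d\beta$ for unique $\alpha$ and $\beta$, and we put
\begin{equation}\label{tame}
u_q(a,b)(g)=-\tfrac12\big([\alpha,b(g)]+[\beta,a(g)]\big).
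\end{equation}
\end{itemize}

Choose cocycles on $G_{K,S}$ representing the classes of $\Sel^*$, in a linear fashion, and let $z$ be one of them. Let $a$ and $b$ represent classes in $\Sel(V\otimes\psi)$ and $\Sel(V\otimes\psi^{-1})$. Since $G_{K,\Sigma}$ has $p$-cohomological dimension at most two, there is $\eta\in C^2(G_{K,\Sigma},E(1))$ with $d\eta=z\cup\{a,b\}$. Define
\begin{equation}\label{form}
B_z(a,b)=\sum_{v\in\Sigma}\inv_v\big(z\cup u_v(a,b)-\eta\big).
\end{equation}
By reciprocity this does not depend on $\eta$. It is linear in each of $z$, $a$ and $b$, and symmetric in $a$ and $b$.

\textbf{Proposition 3.4.1.} \emph{The number $B_z(a,b)$ depends only on the classes of $a$ and $b$. The quadratic form
\[\Phi_z\big((a_\psi)_\psi\big)=\sum_\psi B_z(a_\psi,a_{\psi^{-1}})\]
on the tangent space $\bigoplus_\psi\Sel(V\otimes\psi)$ of $R(F',y)$ is zero in the graded ring $\mathrm{gr}\,R(F',y)$.}

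\emph{Proof.} Take a deformation over $F'$ to $A$, satisfying the local conditions. By Shapiro's lemma for non-abelian $H^1$, it is given by a cochain $\mathbf{c}$ on $G_{K,\Sigma}$ with values in $V'\otimes\m$. Here
\[V'=\mathrm{Maps}(\Delta,V)=\bigoplus_\psi V\otimes\psi,\]
with the pointwise bracket. Let $\mathbf{a}_\psi$ and $\mathbf{w}_\psi$ be the components of its linear and quadratic parts. Then
\[d\mathbf{w}_1=-\tfrac12\sum_\psi\{\mathbf{a}_\psi,\mathbf{a}_{\psi^{-1}}\}.\]
We claim that at each $v\in\Sigma$ the cocycle
\[\mathbf{w}_1-\tfrac12\sum_\psi u_v(\mathbf{a}_\psi,\mathbf{a}_{\psi^{-1}})\]
satisfies the local condition defining $\Sel(V)$.

For $v\in S$, apply (\ref{local}) to the value of $\mathbf{c}$ at each element of $\Delta$, and average over $\Delta$.

For $q\in Q$, the deformation is unramified over $F'$, and the inertia invariants of $V'$ are $V$. So on $G_{K_q}$ we have
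\[\exp(\mathbf{c}(g))=\exp(-\mathbf{x})\exp(\mathbf{c}_0(g))\exp(g\mathbf{x}),\]
where $\mathbf{c}_0$ is unramified with values in $V\otimes\m$, and we may take $\mathbf{x}\in V'\otimes\m$ to have no component in $V\otimes\m$. The component of $\mathbf{c}(g)$ in $V\otimes\m$ is then
\[\mathbf{c}_0(g)-\tfrac12\sum_{\psi\ne1}[\mathbf{x}_\psi,g\mathbf{x}_{\psi^{-1}}].\]
Since $\mathbf{a}_\psi\equiv d\mathbf{x}_\psi$ modulo $\m^2$ for $\psi\ne1$, the claim follows from (\ref{tame}).

Now use $\eta=2z\cup\mathbf{w}_1$ to compute $\sum_\psi B_z(\mathbf{a}_\psi,\mathbf{a}_{\psi^{-1}})$. By the claim every local term vanishes, so this sum is zero in $\m^2$.

If $a$ is a coboundary, then $\epsilon_1a+\epsilon_2b$ is the linear part of a deformation over $E[\epsilon_1,\epsilon_2]/(\epsilon_1^2,\epsilon_2^2)$, obtained by conjugating the deformation $\epsilon_2b$. So $B_z(a,b)=0$, which is the first assertion. Taking the universal deformation modulo $\m^3$ gives the second. $\square$

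\subsection{The pole at the trivial character}

In this subsection we assume that $V=V_y$ is absolutely irreducible, and we write $T=T_y$. The field $E$ stays fixed while $N$ grows. A constant is \emph{bounded} if it is independent of $N$ and of all auxiliary primes.

\textbf{Lemma 3.5.1.} \emph{Let $\Omega/K$ be a finite solvable Galois extension containing $F(\mu_{p^N})$, and let $H$ be the kernel of $G_\Omega$ acting on $(T_x\oplus T_y)/p^N$. Let $T'$ be $T$ or $T(1)$. Let $c_1,\dots,c_m\in H^1(K,T'/p^N)$ be classes whose module of relations over $\cO/p^N$ has bounded exponent. Then the vectors $(c_i(h))_i$, for $h\in H$, span an $\cO$-submodule of $(T'/p^N)^m$ whose cokernel has bounded exponent.}

\emph{Proof.} Let $\mathcal{G}$ be the image of $G_K$ acting on $T_x\oplus T_y\oplus\Z_p(1)$. This representation is semisimple after inverting $p$, so the Lie algebra of $\mathcal{G}$ is reductive. The representation $T'[1/p]$ is irreducible and has a nonzero Sen weight, so the Lie algebra has no invariants on it. By Lazard's theorems \cite{Laz}, the group $H^1(\mathcal{G},T')$ is finite and $H^2(\mathcal{G},T')$ is finitely generated. Thus $H^1(\mathcal{G},T'/p^N)$ has bounded exponent. As in Lemma 3.1.1.ii, adjoining $\Omega$ contributes nothing, because $G_\Omega$ has no invariants on $T'/p^N$. So the kernel of restriction to $H$ has bounded exponent.

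Let $J\subseteq(\cO/p^N)^m$ be spanned by the vectors $(\lambda(c_i(h)))_i$, for $h\in H$ and $\lambda\in T'^\vee$. We have just shown that the annihilator of $J$ has bounded exponent, so its cokernel does too. By Burnside's theorem, the image of $\cO[G_K]$ contains $p^C\mathrm{End}(T')$ for a fixed $C$. The span in the statement is $G_K$-stable, so it contains $p^CJ\otimes T'$. $\square$

\textbf{Proposition 3.5.2.} \emph{Put $s=s(F,y)$ and $r=\dim V$, and suppose $e(F)\ge sr$. For every sufficiently large $N$ there is an admissible $\chi$, unobstructed at $x$ and $y$, such that $\Phi_z$ has rank at least $2s+1$ for every nonzero $z\in\Sel^*\otimes\overline{E}$.}

\emph{Proof.} Choose cocycles $z_1,\dots,z_s$ with values in $T(1)$ which represent a basis of $\Sel^*$. Choose $m_0,m_0'\in T$ with $[m_0,m_0']\ne0$, and put $\lambda=\langle\,\cdot\,,[m_0,m_0']\rangle$. Let $\chi_0$ be given by Proposition 3.3.2, and let $c_1,\dots,c_{e(F)}$ be a basis of $\Sel_{\chi_0}(T/p^N)$.

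\textbf{Step One: adding $s$ primes of type II.} We choose primes $q_1,\dots,q_s$ of type II, with Frobenius elements $\sigma_1,\dots,\sigma_s$, and characters $\chi_j=\chi_{j-1}+t_j\chi_{q_j}$. Each $q_j$ will be new for $\chi_{j-1}$, and Lemma 3.3.1 supplies a unit $t_j$ making $\chi_j$ unobstructed at $x$ and $y$. We require that the determinants
\[D_j=\det\big(c_i(\sigma_l)\big)_{i\le jr,\ l\le j},\qquad D'_j=\det\big(\lambda(z_i(\sigma_l))\big)_{i,l\le j}\]
have bounded valuation in $\cO/p^N$. In $D_j$ each entry is a column of length $r$, and $D_0=D'_0=1$.

Suppose this is done for $j-1$. Take $H$ as in Lemma 3.5.1, with $\Omega=\Omega_{Q(\chi_{j-1})}K_{\chi_{j-1}}$. By Lemma 3.1.1.i, the Frobenius elements of new primes of type II fill a coset of $H$. The map $h\mapsto(c_i(h),z_i(h))_i$ is a homomorphism on $H$. Choose generators of its image and lift their coordinates to $\cO$. On the coset, $D_j$ and $D'_j$ then become polynomials over $\cO$ in integer variables, of degrees at most $r$ and $1$.

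As a polynomial in the entries of its last $r$ columns, $D_j$ has $\pm D_{j-1}$ as a coefficient of top degree. By Lemma 3.5.1 there is an $\cO$-linear substitution for our variables which turns these entries into constants plus $p^C$ times independent variables, modulo $p^N$, with $C$ bounded. So our polynomial $D_j$ has a coefficient of bounded valuation. The same argument applies to $D'_j$: the relations among the $z_i$ modulo $p^N$ have bounded exponent, because $H^1(G_{K,S},T(1))$ is finitely generated.

Since $r+1<p$, Proposition A.2 gives an element of the coset at which both determinants have bounded valuation. Chebotarev's theorem now provides $q_j$. At the end we put $\chi=\chi_s$.

\textbf{Step Two: classes with prescribed ramification.} Relax the Selmer structure of $\chi_0$ on $T/p^N$ at $q_1,\dots,q_s$. Since its dual Selmer group vanishes, there are classes with arbitrary restrictions to inertia at these primes. The bound on $D_s$ shows that
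\[\Sel_{\chi_0}(T/p^N)\to\bigoplus_jH^1_{\mathrm{ur}}(K_{q_j},T/p^N)\]
has cokernel killed by $p^C$, with $C$ bounded. After multiplying by $p^C$ we can therefore prescribe the unramified parts too.

Thus for each $j$ there are classes $\overline a_j,\overline b_j\in\Sel_\chi(T/p^N)$ which vanish at $q_l$ for $l\ne j$ and satisfy
\[\overline a_j|_{q_j}=\chi\otimes p^Cm_0,\qquad\overline b_j|_{q_j}=\chi\otimes p^Cm_0'.\]
By Proposition 3.2.1, lift them to cocycles $a_j$ with values in $T^+$ and $b_j$ with values in $T^-$.

\textbf{Step Three: the residue.} Formula (\ref{form}) makes sense over $\Lambda[1/p]$, where $\xi$ is invertible. It defines elements $B_{z_i}(a_j,b_j)\in\Lambda[1/p]$ which specialize to the forms of \S3.4 at every $\psi\ne1$. The cochain $\eta$ can be taken with values in $\Lambda(1)$. For $v\in S$, the map $u_v$ has bounded denominators on the lattice $Z_v\cap Z^1(K_v,T)$. So the terms at $S$ lie in $p^{-C'}\Lambda$, with $C'$ bounded.

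Let $q\in Q(\chi)$, and drop the indices. Choose $\tau$ in the inertia group with $\chi(\tau)=1$. In (\ref{tame}) we have
\[\alpha=(X-1)^{-1}a(\tau),\qquad\beta=(X^{-1}-1)^{-1}b(\tau).\]
Let $m,m'\in\ft/p^N$ be the reductions of $a(\tau)$ and $b(\tau)$ modulo $\xi$. The reductions of $a$ and $b$ then have local classes $\chi\otimes m$ and $\chi\otimes m'$. The cochain $\xi u_q(a,b)$ is integral. Modulo $\xi$ it is the cocycle $-\frac12([m,b]-[m',a])$, whose class is $-\chi\otimes[m,m']$. Therefore
\[\xi\cdot\inv_q\big(z\cup u_q(a,b)-\eta\big)\equiv-\inv_q\big(z\cup(\chi\otimes[m,m'])\big)\pmod\xi.\]
If $q$ has type I this is zero, because $\ft$ is abelian. If $q$ has type II it is $\langle z(\Frob_q),[m,m']\rangle$ times a unit depending only on $q$ and $\chi$, because $z$ is unramified and $\chi$ is totally ramified. Summing over all places gives
\[p^{C'}\xi\,B_{z_i}(a_j,b_j)\in\Lambda,\qquad p^{C'}\xi\,B_{z_i}(a_j,b_j)\equiv\nu_j\,p^{2C+C'}\lambda(z_i(\sigma_j))\pmod\xi,\]
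where the $\nu_j$ are units. Let $\mathbf{D}\in\Lambda$ be the determinant of this $s\times s$ matrix. By the bound on $D'_s$, the image of $\mathbf{D}$ in $\Lambda/\xi=\cO/p^N$ has bounded valuation.

\textbf{Step Four: specialization.} Suppose that $\mathbf{D}$ is nonzero at no more than $2s$ of the nontrivial $p^N$th roots of unity. These roots form a set stable under $\Gal(\overline E/E)$, so their orders are at most $p^{N_0}$ with $N_0$ bounded. A polynomial in $\cO[X]$ representing $\mathbf{D}$ is then divisible by $(X^{p^N}-1)/(X^{p^{N_0}}-1)$. Its value at $1$ is divisible by $p^{N-N_0}$, which is impossible for large $N$.

So $\mathbf{D}$ is nonzero at $2s+1$ or more characters $\psi$. For each of these and each $z\ne0$, the pairing $B_z$ between $\Sel(V\otimes\psi)$ and $\Sel(V\otimes\psi^{-1})$ is nonzero. The form $\Phi_z$ is an orthogonal sum over the pairs $\{\psi,\psi^{-1}\}$, and each pair containing such a $\psi$ contributes rank at least two. $\square$

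\textbf{Corollary 3.5.3.} \emph{If $V_y$ is absolutely irreducible, there are towers $F'/F$ of arbitrarily large degree, neutral at $x$ and $y$, such that $\mathrm{gr}\,R(F',y)$ is a quotient of a normal complete intersection domain of dimension $e(F')$, after a finite extension of $E$.}

\emph{Proof.} By Propositions 3.3.2 and 3.2.1, we can first make $e(F)$ as large as we like by an extension neutral at both points. This changes neither $s$ nor the image of the Galois group on $V_y$. Now apply Propositions 3.5.2, 3.4.1 and A.1. The polynomial ring has $e(F')+s$ variables, and there are $s$ quadrics. $\square$

\section{Proofs of the main results}

\subsection{Removing the excess locus}

\textbf{Theorem 4.1.1.} \emph{Let $(F,S,\rb)$ be prepared, and let $x\in\E(F)$ be a point at which the map to Sen weights is quasi-finite. There are towers $F'/F$ of admissible extensions, of arbitrarily large degree, with $\dim R(F',x)\le e(F')$.}

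\emph{Proof.} For a tower $F'/F$, let $\mathscr{B}(F')\subseteq\E(F)$ be the preimage of the union of the components of $\E(F')$ of dimension greater than $e(F')$. It is Zariski closed. Lemma 2.1.1 and Krull's principal ideal theorem give two facts.
\begin{enumerate}
\item If $F'/F$ is neutral at $x$, then every component of $\mathscr{B}(F')$ through $x$ has dimension greater than $e(F)$.
\item If in addition $F''/F'$ is neutral at $x$, then $\mathscr{B}(F'')\subseteq\mathscr{B}(F')$ near $x$. This is the first fact, applied over $F'$.
\end{enumerate}

The local ring of $\E(F)$ at $x$ is Noetherian. So among the towers neutral at $x$ we may choose $F'$ for which the germ of $\mathscr{B}(F')$ at $x$ is minimal. Suppose this germ is nonempty, and let $Y$ be an irreducible component of $\mathscr{B}(F')$ through $x$. Then $\dim Y>e(F)$.

Suppose $y$ is a point at which $\ad^0\rho_y$ becomes isomorphic to its complex conjugate over $F'$. For each $w|p$, the differences of the Sen weights of $\rho_y$ at $w$ then agree, as a multiset, with those at the conjugate place $\overline w$. The determinant is fixed, so the weights at $\overline w$ are given by one of finitely many affine-linear functions of the weights at $w$. Hence the weights of $y$ lie in a fixed finite union of affine spaces of dimension $(n-1)d=e(F)$.

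The weight map is quasi-finite at $x$ and $\dim Y>e(F)$. So some $y\in Y$ has weights outside this union, and for this point $V_y$ is absolutely irreducible over $F'^+$.

By Corollary 3.5.3, there is a tower $F''/F'$, neutral at $x$, with $\dim R(F'',y)\le e(F'')$. Thus $y\notin\mathscr{B}(F'')$. Since $Y$ is irreducible, $\mathscr{B}(F'')\cap Y$ has smaller dimension than $Y$ at every point, and in particular at $x$. By the second fact, the germ of $\mathscr{B}(F'')$ is strictly smaller than that of $\mathscr{B}(F')$. This contradicts minimality.

So $x\notin\mathscr{B}(F')$, which is the required inequality. By the second fact it persists in all further extensions neutral at $x$, and Proposition 3.3.2 provides such extensions of arbitrarily large degree. $\square$

\subsection{Proofs of Theorems 1.2 and 1.3}

\emph{Proof of Theorem 1.2.} Make the preliminary base change of \S2.2. By Proposition 2.2.4 and Theorem 4.1.1, there are fields $F'$ with $\dim R(F',x)\le e(F')$. The base change of $\pi$ to $F'$ is cuspidal, because $\rho|_{G_{F'}}$ is irreducible, and it again satisfies (a)--(d).

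Apply Proposition 2.2.3 over $F'$. For $\PGL_n$, the dimension of $\X$ at $x'$ is at most
\[e(F')=\dim\cW-l(G).\]
For $\GL_n$ it is at most
\[e(F')+[F'^+:\Q]+1+\delta_{F'}=\dim\cW-l(G)+\delta_{F'}.\]

For the lower bound, (a) and the control theorem \cite{Urb,BW} identify the generalized $x'$-eigenspace in $H^*(K^p,\mathcal{D}_\lambda)$ with the one in classical cohomology. The latter is cuspidal, so it lies in a range of $l(G)+1$ consecutive degrees. Newton's argument \cite[Appendix B]{Han1} uses only this property, so the weight need not be regular. It shows that every component through $x'$ has dimension at least $\dim\cW-l(G)$. $\square$

\emph{Proof of Theorem 1.3.} Here $V_x$ is absolutely irreducible, so Corollary 3.5.3 applies with $y=x$. Put $R'=R(F',x)$. By Proposition 2.2.3, the ring $R'$ surjects onto the completed local ring of $\X^{\mathrm{red}}$ at $x'$. By Newton's bound, this quotient has dimension at least $e(F')$.

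A proper quotient of a Noetherian domain of finite dimension has smaller dimension. So $\mathrm{gr}\,R'$ is equal to the normal complete intersection domain of Corollary 3.5.3. It follows that $R'$ is itself a normal complete intersection domain of dimension $e(F')$. For the same reason of dimension, the surjection from $R'$ is an isomorphism. $\square$

\subsection{Elliptic curves}

\emph{Proof of Corollary 1.4.} Let $C$ be the curve, and take $p>16$ of good reduction. The central character is trivial and the Hodge--Tate weights are $0$ and $1$. The roots of Frobenius over $\mathbf{F}_p$ are distinct, and the chosen root has valuation $0$ or $\frac12$. This gives (a). Condition (b) holds for large $p$ by Serre's open image theorem \cite{Ser}, and (d) holds by purity.

It remains to check (c). Suppose first that $C$ is not geometrically isogenous to its conjugate $C^c$. By \cite[\S6]{Ser} and Faltings's isogeny theorem, the Galois image on $C[p]\times C^c[p]$ contains $\SL_2(\mathbf{F}_p)^2$ for large $p$. So (c) is empty.

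Otherwise there is an isogeny $C\to C^c$, unique up to a rational scalar. It identifies the trace zero endomorphisms of $H^1(C)$ and $H^1(C^c)$ canonically. This extends $\ad^0\rho$ to $G_{F^+}$, and the extension is integral if $p$ does not divide the degree. In the Betti realization, each complex conjugation exchanges the Hodge types $(1,-1)$ and $(-1,1)$. So both of its eigenspaces have dimension at most two. $\square$

\appendix
\section{Some commutative algebra}

\textbf{Proposition A.1.} \emph{Let $\Phi_1,\dots,\Phi_s$ be quadratic forms in $m$ variables over a field of characteristic zero. Suppose that every nontrivial linear combination of them over the algebraic closure has rank at least $2s+1$. Then they generate a prime ideal, and the quotient is a normal complete intersection of dimension $m-s$.}

\emph{Proof.} We may assume that $s>0$ and that the field is algebraically closed. The Jacobian matrix has rank less than $s$ exactly on the union of the radicals of the nontrivial combinations. This union has dimension at most $(s-1)+m-(2s+1)=m-s-2$. Every component of the zero locus has dimension at least $m-s$. So every component is generically smooth of dimension exactly $m-s$, and the zero scheme is a complete intersection which is regular in codimension one. It is normal by Serre's criterion. It is a cone, hence connected, and so it is integral. $\square$

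\textbf{Proposition A.2.} \emph{Let $f,g\in\cO[u_1,\dots,u_m]$ be nonzero, with $\deg f+\deg g<p$. There is a point $u\in\Z^m$ at which the valuation of each of $f(u)$ and $g(u)$ equals the least valuation of a coefficient of that polynomial.}

\emph{Proof.} Divide $f$ and $g$ by powers of $\varpi$ so that both are nonzero modulo $\varpi$. The reduction of $fg$ is then a nonzero polynomial of degree less than $p$, so it does not vanish identically on $\mathbf{F}_p^m$. $\square$

\begin{thebibliography}{AHTW}
\bibitem[AC]{AC} L. A'Campo, \emph{Rigidity of automorphic Galois representations over CM fields}, Int. Math. Res. Not. (2024).
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne and D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem[ArC]{ArC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120 (1989).
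\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BGW]{BGW} D. Barrera Salazar, A. Graham and C. Williams, \emph{The non-abelian Leopoldt conjecture and equalities of $\mathcal{L}$-invariants}, arXiv:2603.18961.
\bibitem[BHS]{BHS} C. Breuil, E. Hellmann and B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem[Bir]{Bir} B. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. A 265 (1962).
\bibitem[BW]{BW} D. Barrera Salazar and C. Williams, \emph{Parabolic eigenvarieties via overconvergent cohomology}, Math. Z. 299 (2021).
\bibitem[CM]{CM} F. Calegari and B. Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu 8 (2009).
\bibitem[FKP]{FKP} N. Fakhruddin, C. Khare and S. Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).
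\bibitem[Fu]{Fu} W. Fu, \emph{A derived construction of eigenvarieties}, arXiv:2110.04797.
\bibitem[GM]{GM} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).
\bibitem[Gur]{Gur} R. Guralnick, \emph{Small representations are completely reducible}, J. Algebra 220 (1999).
\bibitem[Han1]{Han1} D. Hansen, \emph{Universal coefficients for overconvergent cohomology and the geometry of eigenvarieties}, with an appendix by J. Newton, arXiv:1209.0710.
\bibitem[Han2]{Han2} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, with an appendix by J. Newton, J. reine angew. Math. 730 (2017).
\bibitem[Hid]{Hid} H. Hida, \emph{Automorphic induction and Leopoldt type conjectures for $\GL(n)$}, Asian J. Math. 2 (1998).
\bibitem[HLTT]{HLTT} M. Harris, K.-W. Lan, R. Taylor and J. Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).
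\bibitem[HT]{HT} D. Hansen and J. Thorne, \emph{On the $\GL_n$-eigenvariety and a conjecture of Venkatesh}, Selecta Math. 23 (2017).
\bibitem[KT]{KT} C. Khare and J. Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
\bibitem[Lab]{Lab} J. Labute, \emph{Mild pro-$p$-groups and Galois groups of $p$-extensions of $\Q$}, J. reine angew. Math. 596 (2006).
\bibitem[Laz]{Laz} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem[McD]{McD} V. McDonald, \emph{Eigenvarieties over CM fields and trianguline representations}, arXiv:2504.18319.
\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Diophantine stability}, with an appendix by M. Larsen, Amer. J. Math. 140 (2018).
\bibitem[Nek]{Nek} J. Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).
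\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Schm]{Schm} A. Schmidt, \emph{\"Uber Pro-$p$-Fundamentalgruppen markierter arithmetischer Kurven}, J. reine angew. Math. 640 (2010).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
\bibitem[Urb]{Urb} E. Urban, \emph{Eigenvarieties for reductive groups}, Ann. of Math. 174 (2011).
\end{thebibliography}

\end{document}
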